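\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amsthm,amssymb,enumitem}
\setlist[enumerate]{label=\emph{(\roman*)}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb{R}}
\newcommand\ii{\textnormal{i}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cI{\mathcal{I}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\tO{\widetilde{O}}
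\newcommand\loc{\textnormal{loc}}

\title[Orbiting solitons for the cubic Schr\"odinger equation]{Construction of solitons orbiting each other for all time for the three-dimensional cubic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the focusing cubic Schr\"odinger equation
\[
\ii\partial_t u+\Delta u+|u|^2u=0,\qquad (t,x)\in\RR\times\RR^3,
\]
we construct solutions with smooth, compactly supported initial data which remain, for all $t\geq0$, close in $H^1$ to two solitary waves turning around each other. The distance $\sigma(t)$ between the waves, in units of their width, and the angle of rotation $\theta(t)$ satisfy, for large $t$,
\[
\sigma(t)\leq 2\log\log t+C,\qquad \theta(t)\geq \frac{c\,t}{\log t\,\log\log t}.
\]
The same holds for $K$ solitary waves at the vertices of a rotating regular polygon.

Outside the integrable case, the multi-solitons known so far for Schr\"odinger equations with a power nonlinearity separate at least like $\log t$. Our result shows that either solitons can separate at a much slower rate, or the soliton resolution conjecture fails for this equation. The proof combines a rotating profile with doubly exponentially small error and a dispersive estimate for the radiation emitted in the distant past.
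\end{abstract}
\maketitle

\section{Introduction}

\subsection{The cubic Schr\"odinger equation in dimension three}
This article concerns the equation
\begin{equation}\label{nls}\tag{NLS}
\ii\partial_t u+\Delta u+f(u)=0,\qquad f(u)=|u|^2u,\qquad (t,x)\in\RR\times\RR^3,
\end{equation}
a basic non-integrable model of self-focusing. The Cauchy problem is locally well-posed in $H^1(\RR^3)$, and a solution can be continued as long as its $H^1$ norm stays bounded \cite{Ca}. The equation is invariant under phase shifts, isometries of $\RR^3$, Galilean boosts and the scaling $u\mapsto\lambda u(\lambda^2t,\lambda x)$. The flow preserves the mass and the energy
\[
M(u)=\frac12\int|u|^2,\qquad E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4,
\]
whose product is scale invariant.

A solitary wave, or soliton, is a Galilean boost of a nonzero $H^1$ solution of the form $e^{\ii\lambda^2t}\phi(x)$. The main example is $e^{\ii t}Q$, where the ground state $Q$ is the positive radial $H^1$ solution of
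\[
\Delta Q-Q+Q^3=0 .
\]
The Pohozaev identities give $E(Q)=M(Q)$. As a function of $r=|x|$, the ground state satisfies, for all $j\geq0$,
\begin{equation}\label{asympQ}
Q^{(j)}(r)\sim(-1)^j\kappa\,r^{-1}e^{-r}\quad\mbox{as $r\to+\infty$},\qquad 4\pi\kappa=\int Q^3(x)e^{x_1}dx.
\end{equation}

\subsection{Previous results and motivation}
For the integrable cubic equation on the line, explicit formulas \cite{ZS} show that two solitons can
\begin{itemize}
\item[(a)] separate linearly in time,
\item[(b)] separate logarithmically in time,
\item[(c)] stay bound to each other and oscillate forever.
\end{itemize}
It is natural to ask which of these behaviors survive without integrability.

Behavior (a) occurs for all energy subcritical powers and in all dimensions \cite{Me,MM,CMM}; see \cite{Pe,RSS} for its asymptotic stability under spectral assumptions. Behavior (b) was obtained by Nguyen \cite{Ng} for all such powers except the mass critical one, following the work of Martel and Rapha\"el \cite{MR} on polygons of bubbles in the mass critical case. It has since been found in several other models \cite{Ar,GI,LY}. For some equations it is known that strongly interacting pure $2$-solitons can follow no other law \cite{Je,JKL}.

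The persistence of (c) is the main question raised by Martel and Nguyen in \cite{MN}. For a non-integrable cubic system on the line, they considered two solitons with different amplitudes and equal velocities, which would be bound in the integrable case, and they obtained a new logarithmic regime instead. To our knowledge, in every multi-soliton constructed so far for a non-integrable Schr\"odinger equation with a power nonlinearity, the solitons separate at least like $\log t$.

In dimension two or more there is another candidate for (c), since the attraction between two solitons may be balanced by the centrifugal force. Such spiraling pairs and rotating rings are familiar in optics, both from formal and numerical studies \cite{PSM,DK} and from experiments with incoherent beams \cite{SSS}. Two effects work against their survival in infinite time. The force decays exponentially with the distance, so that circular orbits are unstable. Moreover, a rotating source resonates with the continuous spectrum and is expected to radiate. Even for the gravitational Hartree equation, where the attraction has long range, the $2$-solitons of \cite{KMR} follow unbounded Kepler orbits, and elliptic orbits are treated in \cite{Wu} on finite time intervals.

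We prove here that for \eqref{nls} the orbital motion can last forever.

\subsection{Main results}
Fix an integer $K\geq2$ and let
\[
\nu=\frac1{2\sin(\pi/K)}
\]
be the radius of the regular $K$-gon with side $1$. The case of two solitons corresponds to $K=2$ and $\nu=\frac12$. We denote by $R_\theta$ the rotation of angle $\theta$ around the $x_3$-axis, and $e_1=(1,0,0)$.

\begin{theorem}\label{th:1}
There exist $c,C>0$ such that the following holds for every sufficiently large $\sigma_0$. There exist a solution $u\in\mathcal C([0,+\infty),H^1)$ of \eqref{nls} with $u(0)\in\mathcal C_c^\infty(\RR^3)$, and real $\mathcal C^1$ functions $\lambda,\gamma,\sigma,\theta$ with $\sigma(0)=\sigma_0$ and $\theta(0)=0$, such that
\[
u(t,x)=e^{\ii\gamma(t)}\sum_{k=0}^{K-1}\lambda(t)Q\big(\lambda(t)(x-z_k(t))\big)+\varepsilon(t,x),
\qquad z_k=\frac{\nu\sigma}{\lambda}R_{\theta+\frac{2\pi k}K}e_1,
\]
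where, for all $t\geq0$,
\begin{gather}
|\lambda(t)-1|+\|\varepsilon(t)\|_{H^1}\leq Ce^{-\sigma_0/2},\qquad
\|\varepsilon(t)\|_{L^4}\leq Ce^{-\sigma(t)/2},\label{th:a}\\
\sigma\geq\sigma_0-1,\qquad |\dot\sigma|\leq\exp\big(-ce^{\sigma/2}\big),\qquad
c\leq\sigma e^{\sigma/2}\,\dot\theta\leq C.\label{th:b}
\end{gather}
Moreover, for all $t$ large enough,
\begin{equation}\label{th:c}
\sigma(t)\leq2\log\log t+C,\qquad \theta(t)\geq\frac{c\,t}{\log t\,\log\log t}.
\end{equation}
\end{theorem}

Thus the solitons perform infinitely many revolutions, and their distance stays far below the logarithmic law.

The soliton resolution conjecture predicts that a solution which is bounded in $H^1$ decomposes, as $t\to+\infty$, into a free wave and finitely many solitary waves whose mutual distances tend to infinity (see \emph{e.g.} \cite{Ta}). In particular, any weak $H^1$ limit of $u(t_n)$, $t_n\to+\infty$, should be zero or the initial value of a solitary wave.

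\begin{corollary}\label{cor}
Let $u$ be as in Theorem~\ref{th:1}. Then one of the following holds.
\begin{enumerate}
\item The solitons separate at a rate which is at most doubly logarithmic: $\sigma(t)\to+\infty$, $\sigma(t)\leq2\log\log t+C$ and $\|\varepsilon(t)\|_{L^4}\to0$ as $t\to+\infty$.
\item For some sequence $t_n\to+\infty$, $u(t_n)$ converges weakly in $H^1$ to a function which is neither zero nor the initial value of a solitary wave. Soliton resolution then fails for an initial datum in $\mathcal C_c^\infty$.
\end{enumerate}
\end{corollary}

\begin{remark}
We expect that (i) holds, with $\sigma(t)\sim2\log\log t$, but we do not prove it; see Section~\ref{discuss}. In case (i), the $H^1$ norm of $\varepsilon$ does not tend to zero, by \eqref{balance} below. Accordingly, the solution is constructed forward in time, and not backward from a pure sum of solitons as in \cite{Me,MM,CMM,MR,Ng,MN}.
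\end{remark}

\begin{remark}
The solutions have the symmetry of the polygon. Within this class, two parameters of the initial data are adjusted by a topological argument (Proposition~\ref{pr:boot}). One corresponds to the instability of $Q$ and the other to the instability of the circular orbit.
\end{remark}

\begin{remark}
The polygonal geometry and the computation of the force follow \cite{MR,Ng}, the topological argument is that of \cite{CMM}, and the linear theory around one soliton is taken from \cite{Sc,ES}. Linear estimates around a slowly modulated soliton appear in \cite{Be}, and around solitons in nearly uniform motion in \cite{Pe,RSS}. The main new points are the rotating profile of Proposition~\ref{pr:app} and the combination of Lemmas~\ref{le:past} and~\ref{le:slow}. This combination controls the radiation for all time, although our bound on its source is not known to be integrable in time, nor even to tend to zero. Section~\ref{formal} explains the mechanism.
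\end{remark}

\subsection{Notation and preliminaries}
We set $\la g,h\ra=\Re\int g\bar h$, $\la x\ra=(1+|x|^2)^{1/2}$, $\|h\|_{H^1}^2=\|h\|_{L^2}^2+\|\nabla h\|_{L^2}^2$, and
\[
f'(u)h=2|u|^2h+u^2\bar h,\qquad \Lambda=1+x\cdot\nabla,\qquad L=-\ii(x_1\partial_2-x_2\partial_1).
\]
Rotations act on functions by $\cR_\theta g=e^{-\ii\theta L}g=g\circ R_{-\theta}$. A function is called \emph{symmetric} if it is even in $x_3$ and invariant under $\cR_{2\pi/K}$. This property is preserved by \eqref{nls}. We put $\cS=\sum_{k=0}^{K-1}\cR_{2\pi k/K}$. We fix a smooth even function $\chi:\RR\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

Constants may depend on $K$. We write $\tO(r)$ for $O(\sigma^Cr)$, where $C$ is some constant. Products of functions centered at different points are estimated by
\begin{equation}\label{inter}
\big\|\la x\ra^ne^{-|x|}e^{-|x-d|}\big\|_{L^1\cap L^\infty}\lesssim_n\la d\ra^{n+3}e^{-|d|}.
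\end{equation}

Radiation is measured in the space $Y=L^\infty+L^4$, the dual of $X=L^1\cap L^{4/3}$. By H\"older's inequality and the dispersive estimate for the free group,
\begin{gather}
\|Wh\|_X\lesssim\|W\|_{L^1\cap L^2}\|h\|_Y,\qquad
\int|W||h|^j\lesssim\|W\|_{L^1\cap L^4}\|h\|_Y^j\quad(j=1,2,3),\label{holder}\\
\|e^{\ii t\Delta}g\|_Y\lesssim\mathsf k(t)\|g\|_X,\qquad \mathsf k(t)=\min(t^{-3/4},t^{-3/2})\in L^1(0,+\infty).\label{free}
\end{gather}
We also use the norm $\|g\|_\loc=\|\la x\ra^{-3}g\|_{L^2}\lesssim\|g\|_Y$.

Let $\cL_+=-\Delta+1-3Q^2$, $\cL_-=-\Delta+1-Q^2$ and $V=f'(Q)$. The linearization of \eqref{nls} at $e^{\ii t}Q$ is $\partial_tg=\cH g$, where $\cH$ is the $\RR$-linear operator
\[
\cH g=\ii(\Delta g-g+Vg).
\]
Note that $\cH(\ii x_jQ)=-2\partial_jQ$. The next lemma collects known results.

\begin{lemma}\label{le:spec}
\begin{enumerate}
\item The kernel of $\cL_+$ is spanned by $\partial_1Q,\partial_2Q,\partial_3Q$, and the kernel of $\cL_-$ by $Q$.
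\item The discrete spectrum of $\cH$ is $\{0,\pm e_0\}$ for some $e_0>0$. The corresponding spectral subspace is the ten-dimensional real space
\[
\cD=\operatorname{span}\{\ii Q,\ \Lambda Q,\ \partial_jQ,\ \ii x_jQ,\ \xi_+,\ \xi_-\},
\]
where $\xi_\pm$ are radial and $\cH\xi_\pm=\pm e_0\xi_\pm$. The elements of $\cD$ and their derivatives are $O(e^{-|x|})$. The spectral projection $\Pi$ onto $\cD$ has kernel $(\ii\cD)^\perp$ and commutes with rotations.
\item For all $t>0$,
\[
\|e^{t\cH}(1-\Pi)g\|_{L^2}\lesssim\|g\|_{L^2},\qquad
\|e^{t\cH}(1-\Pi)g\|_{L^\infty}\lesssim t^{-3/2}\|g\|_{L^1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), see \cite{We,Kw}. The operator $\cH$ has no nonzero eigenvalue on the imaginary axis and no resonance at the thresholds $\pm\ii$. This is established in \cite{MS}, with numerical assistance; see also \cite{CHS,LiY} for the spectral gap and the thresholds, and \cite{Ki} for the absence of embedded eigenvalues. Given these facts, (ii) and (iii) are proved in \cite{Sc}; see also \cite{Be} and \cite[Theorems~1 and~2]{ES}. The decay rate of $\xi_\pm$ is read off from $\xi_\pm=(1\mp\ii e_0-\Delta)^{-1}V\xi_\pm$, since $\Re\sqrt{1\mp\ii e_0}>1$.
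\end{proof}

The coordinates of $\Pi g$ are of the form $\la g,\ii\zeta\ra$ with $\zeta\in\cD$. Thus $\Pi$ acts on tempered distributions, where it commutes with $\cH$ and with $\ii L$. From (iii), we obtain
\begin{equation}\label{locdec}
\|e^{t\cH}(1-\Pi)(\ii Vg)\|_\loc\lesssim\la t\ra^{-3/2}\|g\|_\loc .
\end{equation}

\section{Approximate solution}\label{S:2}

\subsection{Definition of the approximate solution}
The function $e^{\ii t}\cR_{\Omega t}\Phi$ solves \eqref{nls} if and only if
\begin{equation}\label{rot}
\Delta\Phi-\Phi+\Omega L\Phi+f(\Phi)=0.
\end{equation}
For $\sigma$ large and $\beta>0$ small, define
\[
\Omega=\frac{2\beta}{\nu\sigma},\qquad q_k=\nu\sigma R_{2\pi k/K}e_1,\qquad
\cT g(x)=e^{\ii\beta x_2}g(x-q_0),\qquad P=\cT Q.
\]
Thus $P$ is a soliton located at $q_0$, with velocity $2\beta$ tangent to the circle of radius $\nu\sigma$. In the variable $y=x-q_0$, a direct computation gives
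\begin{equation}\label{conj}
\begin{gathered}
\cT^{-1}(\Delta-1+\Omega L)\cT=\Delta-1+\Omega L+\beta^2+\Omega\beta y_1,\\
\cT^{-1}L\cT=L+\nu\sigma(\beta-\ii\partial_2)+\beta y_1,\qquad
\cT^{-1}\Lambda\cT=\Lambda+\nu\sigma\partial_1+\ii\beta y_2 .
\end{gathered}
\end{equation}
Let $H^{s,n}$ be the weighted Sobolev space with norm
\[
\|g\|_{s,n}=\big\|(1-\Delta)^{s/2}\big(\la x/\sigma\ra^ng\big)\big\|_{L^2}.
\]
The norm depends on $\sigma$, but the space does not. Rotations are unitary for this norm, so that $L$ is self-adjoint on $H^{s,n}$. Conjugating $\Delta$ by the weight produces lower order terms of size $O(\sigma^{-1})$. Hence $1-\Delta:H^{s+2,n}\to H^{s,n}$ has an inverse of norm $1+O(\sigma^{-1})$. Note also that $\|g\|_X\lesssim\sigma^{3/2}\|g\|_{0,2}$.

\begin{proposition}\label{pr:app}
There exist $b_0,c_0>0$ and, for large $\sigma$, a $\mathcal C^1$ map $\sigma\mapsto(\beta,\Phi)=(\beta(\sigma),\Phi_\sigma)\in\RR\times H^{2,4}$ such that $\Phi$ is symmetric and, as $\sigma\to+\infty$,
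\begin{gather}
\beta\sim b_0e^{-\sigma/2},\qquad \beta_\sigma:=\frac{d\beta}{d\sigma}\sim-\frac\beta2,\label{beta}\\
\|\Phi-\cS P\|_{2,4}+\|\partial_\sigma(\Phi-\cS P)\|_{2,4}=\tO(e^{-\sigma}),\qquad \|\Phi\|_{3,5}\lesssim1.\label{psi}
\end{gather}
Moreover, the error $\cE=\Delta\Phi-\Phi+\Omega L\Phi+f(\Phi)$ satisfies
\begin{equation}\label{error}
\|\cE\|_{2,4}\leq\rho^2,\qquad\mbox{where}\quad\rho=\rho(\sigma)=\exp\big(-c_0e^{\sigma/2}\big).
\end{equation}
\end{proposition}

\subsection{Proof of Proposition~\ref{pr:app}}
The spectrum of $1-\Delta-\Omega L$ is the whole real line. We remove the resonant angular modes from the rotation term, solve the resulting equation exactly, and then show that its solution has a very small component on these modes.

Write $\beta=be^{-\sigma/2}$, where for the moment $b\in[b_0/2,2b_0]$ is a free parameter and
\[
b_0=\frac{\kappa\sqrt{2\pi n_K}}{\|Q\|_{L^2}},\qquad n_K=\min(K-1,2).
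\]
For a constant $0<s_0\leq\frac14$ to be fixed in step~1, set
\[
\cA=\Omega L\,\chi(\Omega L/s_0),\qquad \cF(\phi)=(1-\Delta-\cA)\phi-f(\phi).
\]
The operator $\cA$ has norm at most $2s_0$ on each $H^{s,n}$ and is a $\mathcal C^1$ function of $(\sigma,b)$ in operator norm. Both $\cA$ and its first derivatives in $(\sigma,b)$ are functions of $L$ bounded by $C\min(1,|\Omega L|)$. Similarly, $\Omega L-\cA$ and its first derivatives are functions of $L$ bounded by $C(\Omega L)^4$.

In steps~1--3, we work in the real subspace of symmetric functions which also satisfy
\begin{equation}\label{rev}
\phi(x_1,-x_2,x_3)=\overline{\phi(x)}.
\end{equation}
It is preserved by $L$, $\cA$ and $f$. It contains $\cS P$ and $Z=\cS[\partial_1Q(\cdot-q_0)]$.

\smallskip
\noindent\textbf{step 1.} Linear problem. Let $\cL=1-\Delta-\sum_kf'(Q(\cdot-q_k))$. We claim that, for large $\sigma$, the map
\begin{equation}\label{bord}
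H^{2,4}\times\RR\ni(\psi,\ell)\mapsto(\cL\psi-\ell Z,\la\psi,Z\ra)\in H^{0,4}\times\RR
\end{equation}
has a uniformly bounded inverse. It is Fredholm of index zero, so it suffices to prove the a priori bound. Otherwise, there are $\sigma_n\to+\infty$ and $(\psi_n,\ell_n)$ of norm one whose images tend to zero. Let $(\psi,\ell)$ be a weak limit in $H^2\times\RR$ of a subsequence of $(\psi_n(\cdot+q_0),\ell_n)$. By symmetry, $\la\psi_n,Z\ra=K\la\psi_n(\cdot+q_0),\partial_1Q\ra$. Hence
\[
\cL_+\Re\psi=\ell\,\partial_1Q,\qquad \cL_-\Im\psi=0,\qquad\la\psi,\partial_1Q\ra=0.
\]
In addition, $\Re\psi$ is even in $y_2$ and $y_3$, and $\Im\psi$ is odd in $y_2$. Testing against $\partial_1Q$ gives $\ell=0$, and then $\psi=0$ by Lemma~\ref{le:spec}~(i). By local compactness and symmetry, the potential term in $\cL\psi_n$ tends to zero in $H^{0,4}$. Thus $\|(1-\Delta)\psi_n\|_{0,4}\to0$ and $\ell_n\to0$, a contradiction.

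The norm of $\cF'(\cS P)-\cL:H^{2,4}\to H^{0,4}$ is at most $2s_0+o(1)$. We fix $s_0$ so small that the claim remains true with $\cF'(\cS P)$ in place of $\cL$ in \eqref{bord}.

\smallskip
\noindent\textbf{step 2.} Lyapunov--Schmidt reduction. In this step and the next one, all remainder estimates hold also for the first derivatives with respect to $(\sigma,b)$. By \eqref{conj},
\begin{equation}\label{resid}
\cF(\cS P)=-\cS\cT\big[(\beta^2+\Omega\beta y_1)Q\big]-\big[f(\cS P)-\cS f(P)\big]+(\Omega L-\cA)\cS P .
\end{equation}
In $H^{0,4}$, the first term is $O(\beta^2)$, the second is $\tO(e^{-\sigma})$ by \eqref{inter}, and the third is $O(\Omega^4\sigma^4)=O(\beta^4)$. The space $H^{2,4}$ is an algebra, uniformly in $\sigma$. By step~1 and the contraction principle, the system
\begin{equation}\label{LS}
\cF(\cS P+\psi)=\ell Z,\qquad\la\psi,Z\ra=0
\end{equation}
has a unique small solution, and $\|\psi\|_{2,4}+|\ell|=\tO(e^{-\sigma})$. This solution is $\mathcal C^1$ in $(\sigma,b)$ by the implicit function theorem. If $\partial$ denotes $\partial_\sigma$ or $\partial_b$, then
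\[
\cF'(\cS P+\psi)\partial\psi-(\partial\ell)Z=-\partial[\cF(\cS P)]+O_{H^{0,4}}(\|\psi\|_{2,4}+|\ell|),\qquad
\la\partial\psi,Z\ra=-\la\psi,\partial Z\ra .
\]
Hence $\|\partial\psi\|_{2,4}+|\partial\ell|=\tO(e^{-\sigma})$ as well.

\smallskip
\noindent\textbf{step 3.} Projection of the error term and choice of $b$. From $\cL_+\partial_1Q=0$, \eqref{inter} and $\|\Omega LZ\|_{L^2}\lesssim\beta$, we have $\|\cF'(\cS P)Z\|_{L^2}\lesssim\beta$. The operator $\cF'(\cS P)$ is symmetric for $\la\cdot,\cdot\ra$. Testing \eqref{LS} against $Z$, we thus find
\[
K^{-1}\ell\,\|Z\|_{L^2}^2=\la\cF(\cS P),\partial_1Q(\cdot-q_0)\ra+\tO(e^{-3\sigma/2}).
\]
The first and third terms of \eqref{resid} contribute $\frac12\Omega\beta\|Q\|_{L^2}^2+\tO(e^{-2\sigma})$ to the scalar product. In the second term, the monomials containing at least two factors not centered at $q_0$ contribute $\tO(e^{-2\sigma})$, by \eqref{inter}. In the other monomials, the phases can be replaced by $1$ at the cost of $\tO(\beta e^{-\sigma})$. What remains is
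\[
-\sum_{k\neq0}\int3Q^2\partial_1Q(y)\,Q(y+q_0-q_k)\,dy=\sum_{k\neq0}\frac{|q_0-q_k|}{2\nu\sigma}\,\cI'(|q_0-q_k|),
\]
where $\cI(r)=\int Q^3(y)Q(y+re_1)dy$. By \eqref{asympQ} and dominated convergence,
\begin{equation}\label{I}
\cI^{(j)}(r)\sim(-1)^j4\pi\kappa^2r^{-1}e^{-r},\qquad j=0,1,2.
\end{equation}
Exactly $n_K$ vertices are at distance $\sigma$ from $q_0$, and the other ones are at distance at least $\sqrt2\,\sigma$. Therefore
\[
\nu\sigma e^{\sigma}K^{-1}\ell\,\|Z\|_{L^2}^2=b^2\|Q\|_{L^2}^2-2\pi n_K\kappa^2+o(1)=(b^2-b_0^2)\|Q\|_{L^2}^2+o(1),
\]
where the remainder and its first derivatives tend to zero as $\sigma\to+\infty$, uniformly in $b$. So $\ell$ vanishes for a unique $b=b(\sigma)$. This function is $\mathcal C^1$, with $b\to b_0$ and $db/d\sigma\to0$. We set $\Phi=\cS P+\psi$ for this value of $b$. Then $\cF(\Phi)=0$, and we have proved \eqref{beta} and the first estimate in \eqref{psi}.

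\smallskip
\noindent\textbf{step 4.} Analyticity in the angle. The operator $(1-\Delta-\cA)^{-1}:H^{1,5}\to H^{3,5}$ is uniformly bounded and commutes with rotations, and
\[
\Phi=(1-\Delta-\cA)^{-1}f(\Phi).
\]
Products of three elements of $H^{2,4}$ are uniformly bounded in $H^{1,5}$, which gives $\|\Phi\|_{3,5}\lesssim1$. The real vector field $D=\ii L/\sigma$ is uniformly bounded from $H^{3,5}$ to $H^{2,4}$. By induction and the Leibniz rule, the numbers $d_j=\|D^j\Phi\|_{2,4}/j!$ are finite and satisfy
\[
d_0\leq C,\qquad (j+1)d_{j+1}\leq C\sum_{j_1+j_2+j_3=j}d_{j_1}d_{j_2}d_{j_3}.
\]
They are thus bounded by the Taylor coefficients of the solution of $v'=Cv^3$, $v(0)=C$. For some $c_1>0$ independent of $\sigma$, we obtain
\[
\|e^{2c_1|L|/\sigma}\Phi\|_{2,4}\leq\sum_{j\geq0}(2c_1)^jd_j\lesssim1 .
\]
Finally, $\cE=(\Omega L-\cA)\Phi$. As a function of $L$, the operator $\Omega L-\cA$ is bounded by $|L|/\sigma$ and vanishes unless $|L|/\sigma\geq\nu s_0/(2\beta)$. Hence $\|\cE\|_{2,4}\lesssim\exp(-c_1\nu s_0/(2\beta))$. This is \eqref{error}, for $c_0$ small enough. \qed

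\subsection{Energy and angular momentum}
Let $M_0=KM(Q)$ and $\jmath(\sigma)=\la L\Phi,\Phi\ra/\|\Phi\|_{L^2}^2$.

\begin{lemma}\label{le:EJ}
Both $E(\Phi)$ and $M(\Phi)$ are equal to $M_0+\tO(e^{-\sigma})$. As $\sigma\to+\infty$,
\begin{equation}\label{EJ}
E(\Phi)M(\Phi)=M_0^2\big(1+\beta^2+o(\beta^2)\big),\qquad \frac{d\jmath}{d\sigma}\sim-\frac12\nu\sigma\beta .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion follows from $E(Q)=M(Q)$, \eqref{inter} and \eqref{psi}. Consequently,
\[
E(\Phi)M(\Phi)=M_0^2+M_0\big[(E+M)(\Phi)-2M_0\big]+\tO(e^{-2\sigma}).
\]
The gradient of $E+M$ at $\cS P$ is $O(\beta)$ in $L^2$, so that $\Phi$ can be replaced by $\cS P$ in the bracket, up to $\tO(e^{-3\sigma/2})$. We have $K(E+M)(P)=2M_0+M_0\beta^2$. Since $(1-\Delta)P=\cT(Q^3-2\ii\beta\partial_2Q+\beta^2Q)$, the cross terms in $(E+M)(\cS P)$ are bounded by
\[
C\sum_{k\neq0}\cI(|q_0-q_k|)+\tO(\beta e^{-\sigma})=O(\sigma^{-1}e^{-\sigma})=o(\beta^2).
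\]
This proves the first formula in \eqref{EJ}. Next, $\la LP,P\ra=\nu\sigma\beta\|Q\|_{L^2}^2$ by \eqref{conj}. By \eqref{inter} and \eqref{psi}, the function $\jmath-\nu\sigma\beta$ and its derivative are $\tO(e^{-\sigma})$. We conclude by \eqref{beta}.
\end{proof}

\subsection{Formal discussion}\label{formal}
This subsection is not used in the proofs. By \eqref{EJ}, the rotating configuration has \emph{more} energy than $K$ solitons at rest at infinite distance: on a circular orbit of an exponential potential, the kinetic energy exceeds the potential energy by a factor of order $\sigma$. Radiation removes energy, so it widens the orbit, whereas a Kepler orbit would shrink. The solution is therefore pushed further into the regime where Proposition~\ref{pr:app} is accurate.

The difficulty is that the binding weakens as $\sigma$ grows, so that the radiation emitted earlier, when the source was larger, could destroy the orbit. If the radiation has local size $\rho$, the torque it exerts is of size $\rho^2$. Hence $\sigma$ is almost constant on time intervals of length $\tau\ll\rho^{-2}$. By the $t^{-3/2}$ dispersive estimate, the waves emitted before such an interval have size $\int_\tau^\infty s^{-3/2}ds\sim\tau^{-1/2}$ at its end. This is larger than $\rho$, and the argument does not close. Any exponent greater than $\frac12$ would suffice, and Lemma~\ref{le:past} gives $\frac9{16}$.

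\subsection{Decomposition around the approximate solution}\label{S:dec}
Let $u$ be a symmetric solution of \eqref{nls}. Given $\mathcal C^1$ functions of time $\sigma,\gamma,\theta,\lambda$, set $\cG w(x)=\lambda e^{\ii\gamma}(\cR_\theta w)(\lambda x)$ and write
\begin{equation}\label{dec}
u=\cG(\Phi_\sigma+h)=U+\eta,\qquad U=\cG\Phi_\sigma,\qquad\eta=\cG h,\qquad g=\cT^{-1}h .
\end{equation}
For functions of time, a prime denotes $\lambda^{-2}\partial_t$. Let
\[
m=(m_\sigma,m_\gamma,m_\theta,m_\lambda)=\Big(\sigma',\ \gamma'-1,\ \theta'-\Omega,\ \frac{\lambda'}\lambda\Big),\qquad
\Gamma=-\ii m_\gamma+\ii m_\theta L-m_\lambda\Lambda .
\]
Then \eqref{nls} becomes
\[
h'=\ii(\Delta-1+\Omega L)h+\ii\big[f(\Phi+h)-f(\Phi)\big]+\ii\cE-m_\sigma\partial_\sigma\Phi+\Gamma(\Phi+h).
\]
Using \eqref{conj} and $\cT^{-1}(\partial_\sigma\cT)=-\nu\partial_1+\ii\beta_\sigma y_2$, we obtain, in the sense of distributions,
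\begin{equation}\label{eq:g}
g'=\cH g+\ii\Omega Lg+\mathbf M+\mathbf R,
\end{equation}
where
\begin{align*}
\mathbf M&=m_\sigma(\nu\partial_1Q-\ii\beta_\sigma y_2Q)-\ii m_\gamma Q+m_\theta(\nu\sigma\partial_2Q+\ii\nu\sigma\beta Q+\ii\beta y_1Q)\\
&\quad-m_\lambda(\Lambda Q+\nu\sigma\partial_1Q+\ii\beta y_2Q),\\
\mathbf R&=\ii(\beta^2+\Omega\beta y_1)g+\ii\cT^{-1}\big[f(\Phi+h)-f(\Phi)-f'(P)h+\cE\big]\\
&\quad+\cT^{-1}(\Gamma-m_\sigma\partial_\sigma)(\Phi-P)+\cT^{-1}\Gamma h+m_\sigma(\nu\partial_1-\ii\beta_\sigma y_2)g .
\end{align*}
Note that $\mathbf M\in\cD$. In the original variables,
\begin{equation}\label{eq:eta}
\ii\partial_t\eta+\Delta\eta+f(U+\eta)-f(U)=-\cE_U,
\end{equation}
where
\begin{equation}\label{EU}
\cE_U=\ii\partial_tU+\Delta U+f(U)=\lambda^2\cG\big[\cE-\ii\Gamma\Phi+\ii m_\sigma\partial_\sigma\Phi\big].
\end{equation}

The four parameters are fixed by requiring that $\Pi g$ have no component along $\ii Q$, $\Lambda Q$, $\partial_1Q$ and $\partial_2Q$. Since $g$ is even in $y_3$, this means that
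\begin{equation}\label{ortho}
\Pi g=\ii p_1y_1Q+\ii p_2y_2Q+a_+\xi_++a_-\xi_-
\end{equation}
for some real numbers $p_1,p_2,a_+,a_-$. Here $p_1$ and $p_2$ measure the deviation of the radial and tangential velocities from those of the circular orbit. We set
\[
p_\pm=p_2\pm\tfrac12\sqrt\sigma\,p_1 .
\]

\section{Dispersive estimates}\label{S:3}

\subsection{Slowly moving solitons}
The first lemma states that around distant and slowly moving solitons, the radiation is controlled by its source and its discrete components. The acceleration of the solitons is not assumed to be integrable.

\begin{lemma}\label{le:lin}
There exist $\epsilon_1,C>0$ with the following property. Let $T>0$, and let $\gamma:[0,T]\to\RR$ and $z:[0,T]\to\RR^2\times\{0\}$ be $\mathcal C^1$ functions with
\[
|\dot\gamma-1|+|\dot z|+|z|^{-1}\leq\epsilon_1 .
\]
Set $z_k=R_{2\pi k/K}z$. Let $F\in L^\infty([0,T],X)$ and let $\eta\in\mathcal C([0,T],H^1)$ be a symmetric solution of
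\begin{equation}\label{lin}
\ii\partial_t\eta+\Delta\eta+\sum_{k=0}^{K-1}f'\big(e^{\ii\gamma}Q(\cdot-z_k)\big)\eta=F .
\end{equation}
Set $v(t,y)=e^{-\ii\gamma(t)}\eta(t,y+z(t))$ and $\omega(t)=B_1\la t\ra^{-9/16}+B_2$, where $B_1\geq0$ and $B_2>0$. If
\[
\|e^{\ii t\Delta}\eta(0)\|_Y+\|F(t)\|_X+\|\Pi v(t)\|_{L^2}\leq\omega(t)+\epsilon_1\|\eta(t)\|_Y\quad\mbox{on $[0,T]$},
\]
then $\|\eta(t)\|_Y\leq C\omega(t)$ on $[0,T]$.
\end{lemma}

\begin{proof}
Let $N=\sup_{[0,T]}\|\eta\|_Y/\omega$, which is finite. Let $A\geq1$ be a large constant to be chosen, and assume $A\epsilon_1\leq1$. We write $\tau=t-s$. Splitting the integrals at $s=t/2$, we see that
\begin{equation}\label{conv}
\int_0^t\mathsf k(\tau)\omega(s)ds\lesssim\omega(t),\qquad
\int_0^t\mathbf 1_{\tau\notin[A^{-1},A]}\,\mathsf k(\tau)\omega(s)ds\lesssim A^{-1/4}\omega(t).
\end{equation}
Moreover, $\omega(s)\leq C_A\omega(t)$ for $0\leq\tau\leq A$.

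\smallskip
\noindent\textbf{step 1.} Reduction to the local norm. By symmetry, the Duhamel formula reads
\[
\eta(t)=\eta_0(t)+\ii\sum_{k}\int_0^te^{\ii\gamma(s)}\big[e^{\ii\tau\Delta}\cR_{2\pi k/K}Vv(s)\big](\cdot-z_k(s))\,ds,
\]
where $\eta_0(t)=e^{\ii t\Delta}\eta(0)-\ii\int_0^te^{\ii\tau\Delta}F(s)ds$. By \eqref{free} and \eqref{conv}, $\|\eta_0\|_Y\lesssim(1+\epsilon_1N)\omega$. Since $\|Vv\|_X\lesssim\|v\|_\loc$, we also obtain
\begin{equation}\label{N}
N\lesssim1+\epsilon_1N+\sup_{[0,T]}\|v\|_\loc/\omega .
\end{equation}

\smallskip
\noindent\textbf{step 2.} Comparison with one soliton at rest. Define
\[
v_1(t)=\ii\int_0^te^{\ii\tau(\Delta-1)}Vv(s)ds,\qquad v_0=v-v_1 .
\]
Then $v_0(t)=e^{-\ii\gamma(t)}\eta_0(t,\cdot+z(t))+\ii\sum_k\int_0^tD_k(t,s)ds$, where
\begin{align*}
D_0&=e^{\ii(\gamma(s)-\gamma(t))}\big[e^{\ii\tau\Delta}Vv(s)\big](\cdot+z(t)-z(s))-e^{-\ii\tau}e^{\ii\tau\Delta}Vv(s),\\
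D_k&=e^{\ii(\gamma(s)-\gamma(t))}\big[e^{\ii\tau\Delta}\cR_{2\pi k/K}Vv(s)\big](\cdot+z(t)-z_k(s)),\qquad k\neq0 .
\end{align*}
For all $k$ we have $\|D_k\|_\loc\lesssim\mathsf k(\tau)N\omega(s)$. By \eqref{conv}, the region $\tau\notin[A^{-1},A]$ contributes $O(A^{-1/4}N\omega(t))$ to $\|v_0(t)\|_\loc$.

Let $\tau\in[A^{-1},A]$. The explicit kernel of $e^{\ii\tau\Delta}$ shows that $e^{\ii\tau\Delta}Vv$ and its gradient are pointwise bounded by $C_A\la y\ra\|v\|_\loc$. Since $|\gamma(t)-\gamma(s)-\tau|+|z(t)-z(s)|\leq A\epsilon_1$, we get
\[
\|D_0\|_\loc\leq C_A\epsilon_1N\omega(t).
\]
For $k\neq0$, we test $D_k$ against $\la y\ra^{-3}w$, where $\|w\|_{L^2}\leq1$. Using $|z_k(t)-z_k(s)|\leq1$,
\[
|\la D_k,\la y\ra^{-3}w\ra|\lesssim\|v(s)\|_\loc\,\big\|Q(\cdot+z(t)-z_k(t))\,e^{-\ii\tau\Delta}(\la y\ra^{-3}w)\big\|_{L^2}.
\]
As $|z-z_k|\geq(\nu\epsilon_1)^{-1}$, the contribution of $D_k$ is at most $C_A\delta_A((\nu\epsilon_1)^{-1})N\omega(t)$, where
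\[
\delta_A(r)=\sup_{|d|\geq r,\ \|w\|_{L^2}\leq1}\int_0^A\big\|Q(\cdot+d)\,e^{-\ii\tau\Delta}(\la y\ra^{-3}w)\big\|_{L^2}d\tau .
\]
We check that $\delta_A(r)\to0$ as $r\to+\infty$. Split $\la y\ra^{-3}w$ into frequencies larger and smaller than some $n\geq1$. The local smoothing estimate $\|Qe^{\ii\tau\Delta}\phi\|_{L^2(\RR\times\RR^3)}\lesssim\|\phi\|_{\dot H^{-1/2}}$ (see \cite{KPV}) shows that the high frequencies contribute $O(A^{1/2}n^{-1/2})$, uniformly in $d$. The low frequency parts form a precompact subset of $L^2$, and so do their free evolutions for $\tau\in[0,A]$. For fixed $n$, their contribution therefore tends to zero as $|d|\to+\infty$, uniformly in $w$.

In conclusion,
\begin{equation}\label{v0}
\|v_0(t)\|_\loc\lesssim(1+\epsilon N)\omega(t),\qquad\epsilon=A^{-1/4}+C_A\epsilon_1+C_A\delta_A((\nu\epsilon_1)^{-1}).
\end{equation}

\smallskip
\noindent\textbf{step 3.} Conclusion. We have $\partial_tv_1=\cH v_1+\ii Vv_0$ and $v_1(0)=0$. Therefore
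\[
v(t)=\Pi v(t)+(1-\Pi)v_0(t)+\int_0^te^{\tau\cH}(1-\Pi)(\ii Vv_0(s))\,ds .
\]
By \eqref{locdec}, \eqref{conv} and \eqref{v0}, $\|v\|_\loc\lesssim(1+\epsilon N)\omega$. Hence $N\lesssim1+\epsilon N$ by \eqref{N}. We choose first $A$ large and then $\epsilon_1$ small, and obtain $N\lesssim1$.
\end{proof}

\subsection{Radiation emitted in the distant past}
The next lemma applies to any bounded solution which is small in $L^3$ outside a slowly varying ball. The idea is that a wave emitted a long time ago from a small region varies slowly in space, at least along spheres. If it were large at one point, it would carry too much mass or energy.

\begin{lemma}\label{le:past}
There exists $\epsilon_2>0$ with the following property. Let $r\geq1$ and let $u\in\mathcal C([0,t_0],H^1)$ be a solution of \eqref{nls} such that, for all $s\in[0,t_0]$,
\[
\|u(s)\|_{H^1}\leq C_0,\qquad\|u(s)\|_{L^3(|x|\geq r+(t_0-s)^{1/4})}\leq\epsilon_2 .
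\]
Then, for all $\tau\geq r^4$, with a constant depending only on $C_0$,
\[
\big\|e^{\ii\tau\Delta}u(t_0)-e^{\ii(t_0+\tau)\Delta}u(0)\big\|_{L^\infty}\lesssim\tau^{-9/16}.
\]
\end{lemma}

\begin{proof}
Let $t=t_0+\tau$. For $T=2^j\tau$, $j\geq0$, set
\[
I=[t-2T,t-T]\cap[0,t_0],\qquad G=\int_Ie^{\ii(t-s)\Delta}f(u(s))\,ds .
\]
By the Duhamel formula and summation in $j$, it suffices to prove that $\|G\|_{L^\infty}\lesssim T^{-9/16}$. The function $G$ is continuous since $f(u)$ is bounded in $L^1$. If $I=[s_1,s_2]$, then $\ii G=e^{\ii(t-s_2)\Delta}u(s_2)-e^{\ii(t-s_1)\Delta}u(s_1)$, and so
\begin{equation}\label{GH1}
\|G\|_{H^1}\leq2C_0 .
\end{equation}
Let $A=3T^{1/4}$, so that $\|u(s)\|_{L^3(|x|\geq A)}\leq\epsilon_2$ on $I$. Let $\vartheta(x)=1-\chi(|x|/A)$. We split $G=G_1+G_2$ according to $f(u)=\vartheta^3f(u)+(1-\vartheta^3)f(u)$.

\smallskip
\noindent\textbf{step 1.} Exterior source. The function $w=\vartheta u$ solves
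\[
\ii\partial_tw+\Delta w=-|u|^2w+2\nabla\vartheta\cdot\nabla u+(\Delta\vartheta)u,
\]
where the last two terms are $O(A^{-1})$ in $L^2$, and $\||u|^2w\|_{L^{6/5}}\leq\epsilon_2^2\|w\|_{L^6}$. On an interval $J\subset I$ of length at most $A$, the endpoint Strichartz estimate \cite{KT} gives
\[
\|w\|_{L^2(J,L^6)}\leq CC_0+C\epsilon_2^2\|w\|_{L^2(J,L^6)} .
\]
For $\epsilon_2$ small, we deduce $\|w\|_{L^2(J,L^6)}\lesssim1$. Since $\|w\|_{L^3}^3\leq\|w\|_{L^2}^{3/2}\|w\|_{L^6}^{3/2}$, it follows that $\int_J\|w\|_{L^3}^3\lesssim A^{1/4}$. The interval $I$ is covered by $O(T/A)$ such intervals. Thus
\begin{equation}\label{G1}
\|G_1\|_{L^\infty}\lesssim T^{-3/2}\int_I\|w(s)\|_{L^3}^3ds\lesssim T^{-1/2}A^{-3/4}\lesssim T^{-11/16}.
\end{equation}

\smallskip
\noindent\textbf{step 2.} Interior source. We have
\[
G_2(x)=\int_I\int_{|y|\leq2A}\frac{e^{\ii|x-y|^2/(4(t-s))}}{(4\pi\ii(t-s))^{3/2}}\,(1-\vartheta^3(y))f(u(s,y))\,dy\,ds .
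\]
Comparing the phases at two points $x$ and $\tilde x$, and adding \eqref{G1}, we obtain
\begin{equation}\label{osc}
|G(x)-G(\tilde x)|\lesssim T^{-3/2}\Big(\big||x|^2-|\tilde x|^2\big|+T^{1/4}|x-\tilde x|\Big)+T^{-11/16}.
\end{equation}

\smallskip
\noindent\textbf{step 3.} Conclusion. Suppose first that $|x|\leq T^{9/16}$. On the ball $|\tilde x-x|\leq T^{3/8}$, the right-hand side of \eqref{osc} is $O(T^{-9/16})$. This ball has volume of order $T^{9/8}$. By \eqref{GH1}, it contains a point where $|G|\lesssim T^{-9/16}$. Hence $|G(x)|\lesssim T^{-9/16}$.

Suppose now that $|x|\geq T^{9/16}$. On the spherical cap $|\tilde x|=|x|$, $|\tilde x-x|\leq T^{9/16}$, the right-hand side of \eqref{osc} is $O(T^{-11/16})$. This cap has area $\pi T^{9/8}$. On any sphere centered at the origin, the integral of $|G|^2$ is at most $2\|G\|_{L^2}\|\nabla G\|_{L^2}$. By \eqref{GH1}, the cap contains a point where $|G|\lesssim T^{-9/16}$, and again $|G(x)|\lesssim T^{-9/16}$.
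\end{proof}

\section{Proof of Theorem~\ref{th:1}}\label{S:4}

\subsection{Bootstrap bounds}
Let $\sigma_0$ be large and $\rho_0=\rho(\sigma_0)$. We consider a symmetric solution with
\begin{equation}\label{initial}
u(0)=\Phi_{\sigma_0}+h(0),\qquad\|h(0)\|_{H^1}+\|h(0)\|_{L^1}\leq\sigma_0\rho_0,\qquad(\sigma,\gamma,\theta,\lambda)(0)=(\sigma_0,0,0,1).
\end{equation}
In Sections~\ref{S:mod}--\ref{S:rad}, we assume that on some interval $[0,T]$ it has a decomposition \eqref{dec}, \eqref{ortho} such that, with $\rho=\rho(\sigma(t))$,
\begin{equation}\label{BS}
\left\{\begin{aligned}
&\sigma\geq\sigma_0-1,\qquad|\lambda-1|+\|h\|_{H^1}\leq e^{-\sigma_0/4},\\
&\|h\|_Y\leq e^{\sigma/8}\rho,\\
&\max(|a_+|,|a_-|,|p_+|,|p_-|)\leq\rho .
\end{aligned}\right.
\end{equation}
Constants are independent of $\sigma_0$ and $T$. The symbol $o(1)$ denotes a quantity which tends to zero as $\sigma_0\to+\infty$, uniformly in $t$ and $T$. We often use that any positive power of $\rho$ is much smaller than any power of $e^{-\sigma}$, and that $\|\eta\|_Y$, $\|h\|_Y$ and $\|g\|_Y$ are comparable.

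\subsection{Modulation equations}\label{S:mod}

\begin{lemma}\label{le:mod}
Let $\mu=2\beta/(\nu\sqrt\sigma)$. On $[0,T]$, we have
\begin{gather}
|m|+\|\cE_U\|_X+\|L\cE_U\|_X=\tO(\rho),\label{m}\\
\Big(\frac{a_\pm}\rho\Big)'=\pm e_0\frac{a_\pm}\rho+o(1),\qquad
\Big(\frac{p_\pm}\rho\Big)'=\mu\Big(\pm\frac{p_\pm}\rho+o(1)\Big).\label{hyp}
\end{gather}
\end{lemma}

\begin{proof}
We estimate $\Pi\mathbf R$ by testing $\mathbf R$ against the elements of $\ii\cD$, and we move the derivatives falling on $g$ or $h$ to the test function. We have
\[
|f(\Phi+h)-f(\Phi)-f'(P)h|\lesssim|\Phi-P||h|+|h|^2+|h|^3 .
\]
By \eqref{inter} and \eqref{psi}, the products of $e^{-|x-q_0|}$ with $\Phi-P$, $L(\Phi-P)$, $\Lambda(\Phi-P)$ and $\partial_\sigma(\Phi-P)$ are $\tO(e^{-\sigma})$ in $L^1\cap L^4$. Using \eqref{holder}, \eqref{error} and $\|h\|_Y\leq e^{-\sigma}$, we obtain
\begin{equation}\label{delta}
\delta:=\|\Pi\mathbf R\|_{L^2}=\tO\big(e^{-\sigma}\|h\|_Y+e^{-\sigma}|m|+\rho^2\big).
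\end{equation}
Now we apply $\Pi$ to \eqref{eq:g}. By \eqref{ortho},
\[
(\cH+\ii\Omega L)\Pi g=-2p_1\partial_1Q-2p_2\partial_2Q+\ii\Omega(p_2y_1-p_1y_2)Q+e_0(a_+\xi_+-a_-\xi_-).
\]
The components along $\Lambda Q$, $\partial_1Q$, $\partial_2Q$ and $\ii Q$ give, up to errors $O(\delta)$,
\begin{equation}\label{four}
m_\lambda=0,\qquad\nu m_\sigma-\nu\sigma m_\lambda=2p_1,\qquad\nu\sigma m_\theta=2p_2,\qquad m_\gamma=\nu\sigma\beta m_\theta .
\end{equation}
Hence $|m|=\tO(\rho+\delta)$. Together with \eqref{delta} and \eqref{BS}, this yields
\[
|m|=\tO(\rho),\qquad\delta=\tO(e^{-7\sigma/8}\rho).
\]
The bounds on $\cE_U$ follow from \eqref{EU}, \eqref{psi} and \eqref{error}.

The remaining components give $a_\pm'=\pm e_0a_\pm+O(\delta)$ and, by \eqref{four},
\begin{align*}
p_1'&=\Omega p_2+\beta m_\theta+O(\delta)=2\Omega p_2+\tO(\delta),\\
p_2'&=-\Omega p_1-\beta_\sigma m_\sigma-\beta m_\lambda+O(\delta)=-\Big(\Omega+\frac{2\beta_\sigma}\nu\Big)p_1+\tO(\delta).
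\end{align*}
We have $\sqrt\sigma\,\Omega=\mu$, and $-(\Omega+2\beta_\sigma/\nu)=(1+o(1))\frac12\sqrt\sigma\,\mu$ by \eqref{beta}. Moreover, $\frac12\sqrt\sigma|p_1|\leq\rho$ and $\tO(\delta)=o(\mu\rho)$. Thus $p_\pm'=\pm\mu p_\pm+o(\mu\rho)$. Finally, $\rho'/\rho=-\frac12c_0e^{\sigma/2}m_\sigma=o(\mu)$, and \eqref{hyp} follows.
\end{proof}

\begin{remark}\label{rk:ift}
The same computation justifies the choice of the parameters. The four coordinates of $\Pi\cT^{-1}(\cG^{-1}u-\Phi_\sigma)$ which are required to vanish are $\mathcal C^1$ functions of $(\sigma,\gamma,\theta,\log\lambda)$ and of $u\in H^{-1}$. Their differential with respect to the parameters, in a direction $m$, is given by the corresponding coordinates of $\mathbf M$, up to $\tO(e^{-\sigma}|m|)$. It is therefore invertible under \eqref{BS}. Since $u$ is $\mathcal C^1$ in time with values in $H^{-1}$, the implicit function theorem shows that the decomposition extends uniquely, with $\mathcal C^1$ parameters, beyond any time at which \eqref{BS} holds. It also depends continuously on the initial data.
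\end{remark}

\subsection{Energy estimates}

\begin{lemma}\label{le:ener}
On $[0,T]$, we have
\begin{equation}\label{balance}
\beta(\sigma)^2+\frac1{2M_0}\|h\|_{H^1}^2=(1+o(1))\,\beta(\sigma_0)^2 .
\end{equation}
Moreover, $\sigma\geq\sigma_0-\frac12$ and $|\lambda-1|+\|h\|_{H^1}\lesssim e^{-\sigma_0/2}$.
\end{lemma}

\begin{proof}
The functions $\Phi$, $\Delta\Phi$, $|\Phi|^3$ and $|h|^3$ are bounded in $X$. Hence $w=\Phi+h$ satisfies
\[
E(w)=E(\Phi)+\tfrac12\|\nabla h\|_{L^2}^2+O(\|h\|_Y),\qquad M(w)=M(\Phi)+\tfrac12\|h\|_{L^2}^2+O(\|h\|_Y).
\]
By Lemma~\ref{le:EJ} and \eqref{BS},
\[
E(w)M(w)-M_0^2=(1+o(1))\Big(M_0^2\beta^2+\frac{M_0}2\|h\|_{H^1}^2\Big).
\]
The left-hand side is constant in time, because $E(w)M(w)=E(u)M(u)$. With \eqref{initial}, this gives \eqref{balance}. The bounds on $\sigma$ and $h$ follow from \eqref{beta}. Last, conservation of mass gives $\lambda=M(w(t))/M(w(0))=1+O(e^{-\sigma_0/2})$.
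\end{proof}

\subsection{Slow variation of the distance}
Estimate \eqref{m} controls $\sigma$ only on time intervals of length about $\rho^{-1}$. Mass and angular momentum give much longer intervals.

\begin{lemma}\label{le:slow}
Let $t\in[0,T]$, $\bar\sigma=\sigma(t)$, $\bar\rho=\rho(\bar\sigma)$ and $t_0=\max(0,t-\bar\rho^{-19/10})$. Then, on $[t_0,t]$,
\[
|\sigma-\bar\sigma|\leq e^{-\bar\sigma}\qquad\mbox{and}\qquad\tfrac12\bar\rho\leq\rho\leq2\bar\rho .
\]
\end{lemma}

\begin{proof}
For $B=1$ and $B=L$, set
\[
J_B=\la BU,U\ra+2\la BU,\eta\ra=2\la BU,u\ra-\la BU,U\ra .
\]
Let $\cN(w)=\ii\Delta w+\ii f(w)$, so that $\partial_tu=\cN(u)$ and $\partial_tU=\cN(U)-\ii\cE_U$. Then
\[
\tfrac12\dot J_B=\la B\partial_tU,\eta\ra+\la BU,\cN(U+\eta)\ra .
\]
By phase and rotation invariance, $\la Bw,\cN(w)\ra=0$ for all $w\in H^{3,5}$. Differentiating this identity at $w=U$, we get
\[
\la B\cN(U),\eta\ra+\la BU,\ii\Delta\eta+\ii f'(U)\eta\ra=0,
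\]
first for $\eta\in H^{3,5}$, and then for $\eta\in H^1$ by density. Therefore
\[
\tfrac12\dot J_B=-\la\ii B\cE_U,\eta\ra+\big\la BU,\ii\big[f(U+\eta)-f(U)-f'(U)\eta\big]\big\ra .
\]
By \eqref{holder}, \eqref{m} and \eqref{BS}, $\dot J_B=\tO(e^{\sigma/4}\rho^2)$. On the other hand, $J_B=\lambda^{-1}\la B\Phi,\Phi\ra+\tO(e^{\sigma/8}\rho)$. The factor $\lambda^{-1}$ cancels in the quotient, and so
\begin{equation}\label{quot}
\Big|\frac{J_L}{J_1}-\jmath(\sigma)\Big|\leq e^{\sigma/2}\rho,\qquad\Big|\frac d{dt}\frac{J_L}{J_1}\Big|\leq e^{\sigma/2}\rho^2 .
\end{equation}
Let $[t_1,t]$ be the largest subinterval of $[t_0,t]$ ending at $t$ on which $|\sigma-\bar\sigma|\leq e^{-\bar\sigma}$. On this interval, $\frac12\bar\rho\leq\rho\leq2\bar\rho$ by the definition of $\rho$. By \eqref{EJ} and \eqref{quot}, for $s\in[t_1,t]$,
\[
|\sigma(s)-\bar\sigma|\lesssim e^{\bar\sigma/2}|\jmath(\sigma(s))-\jmath(\bar\sigma)|\lesssim e^{\bar\sigma}\big(\bar\rho+(t-s)\bar\rho^2\big)\lesssim e^{\bar\sigma}\bar\rho^{1/10}.
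\]
This is much smaller than $e^{-\bar\sigma}$, and thus $t_1=t_0$.
\end{proof}

\subsection{Estimate of the radiation}\label{S:rad}

\begin{proposition}\label{pr:rad}
On $[0,T]$, we have $\|h\|_Y=\tO(\rho)$.
\end{proposition}

\begin{proof}
Fix $t\in[0,T]$ and let $\bar\sigma,\bar\rho,t_0$ be as in Lemma~\ref{le:slow}. We apply Lemma~\ref{le:lin} to $\eta$ on $[t_0,t]$, with $z=\lambda^{-1}\nu\sigma R_\theta e_1$. By \eqref{BS} and \eqref{m}, $|\dot\gamma-1|+|\dot z|+|z|^{-1}=o(1)$.

\smallskip
\noindent\textbf{step 1.} Source and discrete components. Both $\eta$ and $U-e^{\ii\gamma}\sum_kQ(\cdot-z_k)$ are $o(1)$ in $L^2\cap L^4$. Using also \eqref{inter}, we see that \eqref{eq:eta} has the form \eqref{lin} with $|F|\leq|\cE_U|+W|\eta|$, where $\|W\|_{L^1\cap L^2}=o(1)$.

The function $v$ of Lemma~\ref{le:lin} satisfies $(\cR_{-\theta}v)(y)=\lambda e^{\ii\lambda\beta y_2}g(\lambda y)$. When we test it against an element of $\ii\cD$, the dilation and the phase can be moved to the test function, which they change by $o(1)$ in $X$. Since $\Pi$ commutes with rotations, $\|\Pi v\|_{L^2}\leq\|\Pi g\|_{L^2}+o(1)\|g\|_Y$.

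By \eqref{holder}, \eqref{BS}, \eqref{m} and Lemma~\ref{le:slow}, we conclude that, for some constant $C_1\geq2$,
\begin{equation}\label{source}
\|F\|_X+\|\Pi v\|_{L^2}\leq\bar\sigma^{C_1}\bar\rho+\epsilon_1\|\eta\|_Y\quad\mbox{on $[t_0,t]$.}
\end{equation}

\smallskip
\noindent\textbf{step 2.} The case $t_0=0$. By \eqref{initial} and Lemma~\ref{le:slow},
\[
\|e^{\ii\tau\Delta}\eta(0)\|_Y\lesssim\|h(0)\|_{H^1}\lesssim\bar\sigma\bar\rho\quad\mbox{for all $\tau\geq0$.}
\]
Lemma~\ref{le:lin}, with $B_1=0$ and $B_2=2\bar\sigma^{C_1}\bar\rho$, gives the result.

\smallskip
\noindent\textbf{step 3.} The case $t_0>0$. Here $t-t_0=\bar\rho^{-19/10}$. By \eqref{BS}, $u$ is bounded in $H^1$ and $\|u(s)\|_{L^3(|x|\geq2\nu\sigma(s))}=o(1)$ for all $s\in[0,t_0]$. By \eqref{m}, $|\frac d{ds}(2\nu\sigma)^4|\leq1$, and so
\[
2\nu\sigma(s)\leq r+(t_0-s)^{1/4},\qquad\mbox{where}\quad r=2\nu\sigma(t_0).
\]
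Thus Lemma~\ref{le:past} applies. Since $u(0)$ and $U(t_0)$ are bounded in $L^1$, it gives, for $\tau\geq r^4$,
\[
\|e^{\ii\tau\Delta}\eta(t_0)\|_{L^\infty}\lesssim\tau^{-9/16}+\|e^{\ii(t_0+\tau)\Delta}u(0)\|_{L^\infty}+\|e^{\ii\tau\Delta}U(t_0)\|_{L^\infty}\lesssim\tau^{-9/16}.
\]
For $\tau\leq r^4$, we simply use $\|e^{\ii\tau\Delta}\eta(t_0)\|_Y\lesssim\|\eta(t_0)\|_{H^1}\lesssim1$. Hence, for all $\tau\geq0$,
\[
\|e^{\ii\tau\Delta}\eta(t_0)\|_Y\leq\bar\sigma^3\la\tau\ra^{-9/16}.
\]
By \eqref{source}, Lemma~\ref{le:lin} applies with $B_1=\bar\sigma^3$ and $B_2=\bar\sigma^{C_1}\bar\rho$. We obtain
\[
\|\eta(t)\|_Y\lesssim\bar\sigma^3\bar\rho^{\frac{19}{10}\cdot\frac9{16}}+\bar\sigma^{C_1}\bar\rho .
\]
Since $\frac{19}{10}\cdot\frac9{16}=\frac{171}{160}>1$, the proof is complete.
\end{proof}

\subsection{Bootstrap argument}

\begin{proposition}\label{pr:boot}
Let $\sigma_0$ be large enough. Let $\alpha\mapsto h_\alpha\in H^1$ be a continuous family of symmetric functions, indexed by $\alpha\in[-1,1]^2$. Assume that $h(0)=h_\alpha$ satisfies \eqref{initial} and \eqref{ortho}, with
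\begin{equation}\label{shoot}
(a_+,p_+)(0)=\rho_0\,\alpha,\qquad\max(|a_-(0)|,|p_-(0)|)\leq\tfrac12\rho_0 .
\end{equation}
Then, for at least one $\alpha$, the solution with initial data $\Phi_{\sigma_0}+h_\alpha$ is defined on $[0,+\infty)$ and has a decomposition \eqref{dec}, \eqref{ortho} satisfying \eqref{BS} for all $t\geq0$.
\end{proposition}

\begin{proof}
The bounds \eqref{BS} hold at $t=0$. Let $T_\star(\alpha)$ be the supremum of the times $T\geq0$ such that the solution and its decomposition exist and satisfy \eqref{BS} on $[0,T]$. Suppose that $T_\star(\alpha)<+\infty$ for all $\alpha$. The solution is bounded in $H^1$, and the parameters are Lipschitz by \eqref{m}. By the Cauchy theory and Remark~\ref{rk:ift}, both extend beyond $T_\star$, and \eqref{BS} holds on $[0,T_\star]$.

By Lemma~\ref{le:ener} and Proposition~\ref{pr:rad}, the inequalities in the first two lines of \eqref{BS} are strict on $[0,T_\star]$. By \eqref{hyp}, the function $(a_-/\rho)^2$ has a negative derivative at any time where it equals $1$. Since it is initially smaller than $1$, it remains so on $[0,T_\star]$. The same is true of $(p_-/\rho)^2$. Therefore the point
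\[
\Theta(\alpha)=\Big(\frac{a_+}\rho,\frac{p_+}\rho\Big)(T_\star(\alpha))
\]
belongs to the boundary of the square $[-1,1]^2$.

By \eqref{hyp} again, each of the functions $(a_+/\rho)^2$ and $(p_+/\rho)^2$ has a positive derivative at any time of $[0,T_\star]$ where it equals $1$. Hence $\max(|a_+|,|p_+|)/\rho$ is smaller than $1$ on $[0,T_\star)$, and larger than $1$ immediately after $T_\star$. By continuous dependence, $T_\star$ and $\Theta$ are continuous functions of $\alpha$. Moreover, if $\alpha$ is on the boundary of the square, then $T_\star=0$ and $\Theta(\alpha)=\alpha$. Thus $\Theta$ is a retraction of the square onto its boundary, which contradicts Brouwer's theorem.
\end{proof}

\subsection{End of the proof of Theorem~\ref{th:1}}
We first choose the family $h_\alpha$. Let $\cD_0$ be the space of the elements of $\cD$ which are even in $y_3$. For $\zeta\in\cD_0$ and $\sigma=\sigma_0$, define the symmetric function
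\[
\mathcal J\zeta=\cS\cT\big[\chi(|y|/\sqrt{\sigma_0})\,\zeta\big]\in\mathcal C_c^\infty(\RR^3).
\]
The linear map $\Pi\cT^{-1}\mathcal J:\cD_0\to\cD_0$ tends to the identity as $\sigma_0\to+\infty$. Choose a symmetric $\varphi\in\mathcal C_c^\infty$ such that $\|\varphi-\Phi_{\sigma_0}\|_{H^1\cap L^1}\leq\rho_0$. There is then a unique $\zeta_\alpha\in\cD_0$ such that
\[
h_\alpha=\varphi-\Phi_{\sigma_0}+\mathcal J\zeta_\alpha
\]
satisfies \eqref{ortho} with $(a_+,p_+)=\rho_0\alpha$ and $a_-=p_-=0$. It is an affine function of $\alpha$, of size $O(\rho_0)$. Thus \eqref{initial} and \eqref{shoot} hold. Let $u$ be the global solution given by Proposition~\ref{pr:boot}. Its initial value $\varphi+\mathcal J\zeta_\alpha$ belongs to $\mathcal C_c^\infty$.

The remainder in Theorem~\ref{th:1} is
\[
\varepsilon=\cG\big(\Phi-\cS[Q(\cdot-q_0)]+h\big).
\]
By \eqref{psi}, $\|\Phi-\cS[Q(\cdot-q_0)]\|_{H^1}\lesssim\beta$. Moreover, $\|h\|_{L^4}^4\lesssim\||h|^3\|_X\|h\|_Y\lesssim\|h\|_Y$. Hence \eqref{th:a} follows from Lemma~\ref{le:ener} and \eqref{BS}. By \eqref{m},
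\[
|\dot\sigma|\leq\rho^{3/4},\qquad\dot\theta=\lambda^2(\Omega+m_\theta)=(1+o(1))\frac{2b_0}{\nu}\,\sigma^{-1}e^{-\sigma/2},
\]
which proves \eqref{th:b}. In particular $|\frac d{dt}\rho^{-1/2}|\leq1$, and so
\[
\frac{c_0}2e^{\sigma(t)/2}\leq\log\big(t+\rho_0^{-1/2}\big).
\]
This gives the first bound in \eqref{th:c}. It implies $\dot\theta(t)\gtrsim(\log t\,\log\log t)^{-1}$ for large $t$, and the second bound follows by integration. \qed

\subsection{Proof of Corollary~\ref{cor}}
If $\sigma(t)\to+\infty$, then (i) holds by \eqref{th:a} and \eqref{th:c}. Otherwise, $\sigma(t_n)$ is bounded for some sequence $t_n\to+\infty$. By \eqref{th:b}, there is a bounded sequence $s_n>0$ such that $\theta(t_n+s_n)=\theta(t_n)+\pi/K$. After extraction, $s_n\to s$, and the parameters at times $t_n$ and $t_n+s_n$ converge, the angles being taken modulo $2\pi$.

The sequence $u(t_n+\cdot)$ is bounded in $H^1$ and uniformly Lipschitz with values in $H^{-1}$. By the Arzel\`a--Ascoli theorem, a subsequence converges in $L^2$ on compact sets and weakly in $H^1$, locally uniformly in time, to a symmetric solution $w$ of \eqref{nls}, bounded in $H^1$. It is the unique such solution with data $w(0)$ (see \cite{Ca}).

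Let $\mathcal B$ be the unit ball centered at $\lim z_0(t_n)$. By \eqref{th:a}, $\|w(0)\|_{L^2(\mathcal B)}\gtrsim1$, so that $w\neq0$. At time $t_n+s_n$, all the centers are at distance at least $c\sigma_0$ from $\mathcal B$, so that $\|w(s)\|_{L^2(\mathcal B)}=o(1)$. Thus $|w|$ depends on time. But a symmetric solitary wave has zero velocity, and its modulus is then independent of time. Hence $w$ is not a solitary wave, and (ii) holds. \qed

\section{Discussion}\label{discuss}
Theorem~\ref{th:1} shows that a part of behavior (c) survives for the non-integrable equation \eqref{nls}: solitons can oscillate around each other forever, at a distance which is at most of order $\log\log t$. A description of the bounded solutions of \eqref{nls} must therefore allow for more than linear and logarithmic trajectories, even for smooth and compactly supported data.

We have not decided between the two cases of Corollary~\ref{cor}. A solution of \eqref{rot} in $H^1$, close to $\Phi_\sigma$, would be an exact bound state of solitons. We expect that there is none, because every angular mode with $\Omega L>1$ lies in the continuous spectrum and should carry away some energy. If the resulting flux is of size $\exp(-e^{(1+o(1))\sigma/2})$, then the energy balance \eqref{balance} formally leads to $\sigma(t)\sim2\log\log t$, and the upper bound in \eqref{th:c} is sharp. A proof would require a lower bound on a quantity which vanishes to all orders in $\Omega$, as in the problem of small breathers studied by Segur and Kruskal \cite{SK}.

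The integrability of the kernel $\mathsf k$ is used in an essential way in Section~\ref{S:3}. In dimension two, which is the setting of \cite{PSM,DK,SSS}, the free decay rate $t^{-1}$ is not integrable, and our argument does not apply.

\end{document}
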